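\documentclass[aps,prd,preprint,nobibnotes]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Timescales and Ground States of the Ginzburg-Landau Gradient Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of the Ginzburg-Landau gradient flow show vortices forming on a short timescale and interacting on a long one. We prove this separation on the plane near critical coupling, for any winding number and for initial data of arbitrarily large finite energy. At critical coupling every solution converges exponentially to a static multi-vortex. At nearby couplings the formation time stays bounded, while the vortices move on the timescale $|\kappa^2-\kappa_c^2|^{-1}$. We also prove that, for every $\kappa<\kappa_c$ and every $n\ge1$, the axially symmetric $n$-vortex is the unique ground state of winding number $n$.
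\end{abstract}

\maketitle

\section{Introduction}

A field theory with topological solitons is expected to relax in two stages. The fields first settle into solitons, and the solitons then move under their mutual forces. The standard example is the Ginzburg-Landau (GL) model of a superconductor. With lengths in units of the penetration depth, the free energy per unit length of a configuration $u=(\phi,A)$ is
\begin{equation}
\E=\frac12\int_{\mathbb R^2}\Big(|D\phi|^2+B^2+\frac\lambda4w^2\Big),\qquad D=\nabla-iA,\quad B=\curl A,\quad w=1-|\phi|^2 .
\end{equation}
Here $\lambda=2\kappa^2$, and the critical value $\kappa_c^2=1/2$ separates type I ($\lambda<1$) from type II ($\lambda>1$). At $\lambda=1$ there are static solutions with $n$ vortices at arbitrary positions, all of energy $\pi n$ \cite{Bo,JT}.

Mikula, Carrington and Kunstatter \cite{MCK} integrated the gradient flow of $\E$ numerically from data far from equilibrium. Their main finding was a short timescale for vortex formation and a much longer one for vortex interactions, which diverges at $\kappa_c$. They also saw vortices annihilate with anti-vortices. For $\kappa<\kappa_c$ they found that vortices merge, and that the energy $\E_n$ of the axially symmetric $n$-vortex is below $n\E_1$.

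The rigorous results on this picture require special initial data. At $\lambda=1$, Demoulini and Stuart \cite{DS} proved convergence for localized data obeying certain pointwise constraints. Zhao \cite{Zhao} recently proved exponential convergence when the energy is sufficiently close to $\pi n$, and left the case of arbitrary data open. The slow motion, an instance of Manton's moduli space approximation \cite{Manton}, was treated by Stuart \cite{Stuart} for data close to the static solutions, and by Gustafson and Sigal \cite{GS2} for widely separated vortices.

For $\lambda<1$ the $n$-vortex is known to be locally stable \cite{GS1,Gus}. Whether it is the ground state is a question that goes back to \cite{JT}. For $n=1$, global minimality was proved for large $\lambda$ by Rivi\`ere \cite{Riv}, and very recently for all $\lambda$ by Murakami \cite{Mu2}. To our knowledge the case $n\ge2$ has remained open.

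In this paper we prove the separation of timescales with no smallness or sign condition on the data, and no decay condition beyond finite energy (Theorem \ref{main}). For each initial configuration and all $\lambda$ close enough to $1$, the distance travelled by the fields between times $t$ and $t'$ is at most
\[
Ce^{-t/2T}+C|\lambda-1|\,(1+t'-t),
\]
where $T$ is explicit and depends on the data only through $n$. On times of order $|\lambda-1|^{-1}$ the vortices follow the gradient flow of their interaction potential. The case $\lambda=1$ answers Zhao's question. The main new ingredient is a gradient inequality that remains valid when vortices and anti-vortices are both present. We also prove that the $n$-vortex is the unique ground state for all $n\ge1$ and all $\lambda<1$ (Theorem \ref{ground}).

Section \ref{flow} sets up the equations and some identities. Section \ref{axial} treats the ground state, and Section \ref{twod} treats the dynamics. These two sections are independent of each other. Section \ref{concl} lists what remains open, and an appendix covers existence of the flow.

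\section{Flow Equations}
\label{flow}

We write $\rho=|\phi|$, $J={\rm Im}(\bar\phi D\phi)$ and $X^\perp=(-X_2,X_1)$. The norm of $L^2(\mathbb R^2)$ is $\|\cdot\|$, and $\DD_r(x)$ is the disc of radius $r$ about $x$. The flow is
\begin{equation}\label{floweq}
\gamma\,\dot\phi=D^2\phi+\tfrac\lambda2w\phi,\qquad \dot A=J+\nabla^\perp B .
\end{equation}
We allow any ratio $\gamma>0$ of the two relaxation constants. The equations of \cite{MCK} have $\gamma=12\kappa^2$, and those of \cite{Zhao} have $\gamma=1$.

Initial data have bounded $\phi$ and differ by an $H^1$ function from a smooth configuration $u^*$ that equals $(e^{in\theta},n\nabla\theta)$ outside a disc. In a suitable gauge this includes every continuous finite-energy configuration with $\rho\to1$ at infinity. The solution is global and satisfies $\sup\rho(t)\le\max(1,\sup\rho(0))$. For $t>0$ it is \emph{regular}, meaning gauge equivalent to $u^*$ plus a function lying in every $H^k$. These facts are explained in the appendix.

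Put $\epsilon=\lambda-1$ and $U=\frac18\int w^2$, so that $\E=\E_c+\epsilon U$, where $\E_c=\int e$ is the energy at critical coupling. Let $D_\pm=D_1\pm iD_2$ and $\partial_\pm=\partial_1\pm i\partial_2$, and define
\begin{gather*}
\sigma_\pm=D_\pm\phi,\qquad P_\pm=\tfrac12w\mp B,\qquad e_\pm=\tfrac12\big(|\sigma_\pm|^2+P_\pm^2\big),\\
\omega={\rm Im}(\overline{D_1\phi}\,D_2\phi)+\tfrac12wB=\tfrac12\curl(A+J).
\end{gather*}
Bogomolny's identity is $e=e_\pm\pm\omega$, and the winding number is given by $\int\omega=\pi n$. Testing the last expression for $\omega$ against a wide cutoff shows that finite-energy configurations which differ by an $L^2$ function have the same $n$. The symmetry $(\phi,A)\to(\bar\phi,-A)$ exchanges the two signs, so we take $n\ge0$. The \emph{excess} is
\begin{equation}
Q=\E_c-\pi n=\int e_+ .
\end{equation}
We let $\M_n$ be the set of finite-energy configurations of winding number $n$ with $Q=0$. It is nonempty \cite{JT}.

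The negative gradient of $\E_c$ and its size are
\begin{equation}
\tau=D^2\phi+\tfrac12w\phi,\qquad \alpha=J+\nabla^\perp B,\qquad g^2=\|\tau\|^2+\|\alpha\|^2 .
\end{equation}
From $D_-D_+=D^2+B$ and $\bar\phi D\phi=-\frac12\nabla w+iJ$ we obtain
\begin{gather}
\tau=D_-\sigma_++P_+\phi,\qquad i(\alpha_1+i\alpha_2)=\bar\phi\,\sigma_++\partial_+P_+,\label{dirac}\\
X_\pm:=\tfrac12\nabla w\mp J^\perp=\nabla P_\pm\mp\alpha^\perp,\qquad |X_\pm|=\rho|\sigma_\pm| .\label{X}
\end{gather}
Where $\rho>0$ we have $|D\phi|^2=|\nabla\rho|^2+|J|^2/\rho^2$ and $\dv(J^\perp/\rho^2)=B$. There, for any function $h$,
\begin{equation}\label{omegah}
\omega_h:=hB+\frac{\nabla h\cdot J^\perp}{\rho^2}=\dv\frac{hJ^\perp}{\rho^2},\qquad \omega_{w/2}=\omega .
\end{equation}
Both theorems come from subtracting a well chosen $\omega_h$ from the energy density.

\section{Axially symmetric vortices}
\label{axial}

For each $\lambda>0$ and $n\ge1$ there is exactly one static solution of the form
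\begin{equation}\label{ansatz}
\phi=F(r)e^{in\theta},\qquad A=(n-b(r))\nabla\theta
\end{equation}
with $(F,b)\to(0,n)$ at the origin and $(F,b)\to(1,0)$ at infinity \cite{Mu1}. This is the $n$-vortex, and its energy is $\E_n$.

\begin{theorem}\label{ground}
Let $0<\lambda<1$ and $n\ge1$. Every finite-energy configuration $(\phi,A)\in H^1_{\rm loc}\times L^2_{\rm loc}$ of winding number $n$ satisfies $\E\ge\E_n$. Equality holds only for the $n$-vortex, up to translations and gauge transformations. Moreover $\E_n/n$ is strictly decreasing in $n$, so that $\E_{n+n'}<\E_n+\E_{n'}$.
\end{theorem}

As in \cite{Mu2}, we rearrange $\rho$. The difficulty is that this can raise the energy stored in the current. We therefore compare $\E$ with a functional that is smaller than the radial energy, and then show that the two agree at its minimizer.

\subsection{A relaxed radial energy}

Consider pairs $F,b\in H^1_{\rm loc}(0,\infty)$ such that $F$ is nondecreasing, $0\le F\le1$, $0\le b\le n$ and $b(0)=n$, and such that $W=1-F^2$ and $b'/r$ lie in $L^2(r\,dr)$. With $\mu=(1-\lambda)/2>0$, define
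\begin{equation}\label{R1}
\RR=\pi n+\pi\int_0^\infty\Big(S^2+P^2-\frac\mu2W^2\Big)r\,dr,\qquad S=\Big(F'-\frac{Fb}r\Big)_+,\quad P=\frac W2+\frac{b'}r .
\end{equation}
Without the positive part, this is the Bogomolny form of the energy of (\ref{ansatz}). Integrating $Wb'$ by parts gives
\begin{equation}\label{R2}
\frac\RR\pi=nF(0)^2+\int_0^\infty\Big(S^2r+2FF'b+\frac{b'^2}r+\frac\lambda4W^2r\Big)dr .
\end{equation}

The functional $\RR$ attains its minimum, both over all pairs and over $b$ with $F$ fixed. Indeed, (\ref{R2}) bounds $S$, $b'/r$ and $W$ in $L^2(r\,dr)$ along a minimizing sequence. We also have $0\le F'\le S+n/r$ and $|b-n|\le Cr$, and monotonicity gives $W\le C/r$. A subsequence therefore converges weakly in $H^1_{\rm loc}$ to an admissible pair. After expanding $P^2$ in (\ref{R1}), the terms $S^2r+b'^2/r+\lambda W^2r/4$ are lower semicontinuous. The remaining term $\int Wb'\,dr$ converges, because $|\int_R^\infty Wb'\,dr|\le nW(R)\le C/R$.

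The constraint $0\le b\le n$ may be ignored when varying $b$. The $b$-derivative of $S^2r+2FF'b$ is $2F(F'-S)$, which is nonnegative for $b\ge0$ and nonpositive for $b\le0$, so truncating $b$ does not increase (\ref{R2}). A minimizing $b$ thus satisfies
\begin{equation}\label{ELb}
P'=-FS,\qquad P(\infty)=0,
\end{equation}
where the second condition follows from $P\in L^2(r\,dr)$.

\subsection{Comparison with an arbitrary configuration}

Projecting $\phi$ onto the unit disc preserves $n$, and strictly lowers $\E$ unless $\rho\le1$. So assume $\rho\le1$. Let $1-F(|x|)$ be the symmetric decreasing rearrangement of $1-\rho\in H^1$, and let $b$ minimize $\RR(F,\cdot)$.

Since $0\le S\le F'$, there is a Borel function $m:[0,1]\to[0,1]$ with
\[
m(F)F'=F'-S=\min(F',Fb/r)\quad\text{a.e.},\qquad m=1\ \text{on }[0,F(0)].
\]
Put $h(z)=\int_z^1m(z')z'\,dz'$. Then (\ref{ELb}) says that $-b'/r=h(F)$.

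We claim that
\begin{equation}\label{top}
\int\omega_{h(\rho)}=\int\Big(h(\rho)B+m(\rho)\,{\rm Im}(\overline{D_1\phi}\,D_2\phi)\Big)=2\pi n\,h(0),
\end{equation}
and in fact that this holds for every bounded Borel $m$. For $m\equiv1$ it is the definition of $n$, so by linearity we may assume $h(0)=0$. If $h\in C_c^\infty(0,1)$, then (\ref{omegah}) exhibits the integrand as the divergence of an integrable field, and the integral vanishes. In general, approximate $m$ boundedly and almost everywhere by functions giving such an $h$. Dominated convergence applies, because $|h(\rho)|\le Cw$ and ${\rm Im}(\overline{D_1\phi}D_2\phi)$ vanishes a.e.\ on the preimage under $\rho$ of a null set. This proves (\ref{top}).

Completing two squares, with $m$ and $h$ evaluated at $\rho$, we find
\begin{equation}\label{squares}
2\E=4\pi nh(0)+\int\Big(\Big|\frac{J^\perp}\rho+m\nabla\rho\Big|^2+(B-h)^2+(1-m^2)|\nabla\rho|^2+\frac\lambda4w^2-h^2\Big).
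\end{equation}
Rearrangement preserves the integrals of the last two terms. The third term is $|\nabla G(\rho)|^2$, where $G(z)=\int_z^1\sqrt{1-m^2}$, and by the P\'olya-Szeg\H{o} inequality its integral does not increase. Hence
\[
\frac\E\pi\ge2nh(0)+\int_0^\infty\Big((1-m(F)^2)F'^2+\frac\lambda4W^2-h(F)^2\Big)r\,dr .
\]
Integrating $h(F)^2r=-h(F)b'$ by parts gives
\[
2nh(0)=nF(0)^2+2\int_0^\infty\big(h(F)^2r+m(F)FF'b\big)dr .
\]
In both of the cases $F'\le Fb/r$ and $F'>Fb/r$ one has $(1-m^2)F'^2r+2mFF'b=S^2r+2FF'b$. Comparing with (\ref{R2}), we conclude that
\begin{equation}\label{compare}
\E(\phi,A)\ge\RR(F,b).
\end{equation}
An element of $\M_n$ has $\E=\pi n+\epsilon U<\pi n$, so $\min\RR<\pi n$.

\subsection{The minimizer}

Now let $(F,b)$ minimize $\RR$ over all pairs. We show that $S>0$ wherever $F>0$. For the $n$-vortex itself this inequality appears in \cite{GS1}, but here it must be derived for the relaxed problem. Define
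\[
Y=\mu W-P,\qquad \Theta(r)=\int_0^r(S^2+F^2Y)\,r'dr' .
\]
Take a bounded $\nu\ge0$ with compact support in $(0,\infty)$, and replace $F$ by $F\exp(-\delta\int_r^\infty\nu)$. This is admissible for $\delta>0$. It is also admissible for small $\delta<0$ if $\nu\le CF'$. The derivative of $\RR$ at $\delta=0$ is $2\pi\int\nu\,(rFS-\Theta)\,dr$. Thus $rFS\ge\Theta$ a.e., with equality a.e.\ on $\{F'>0\}$. Since $S=0$ where $F'=0$, it follows that $rFS=\Theta_+$.

Let $r_0=\inf\{r:F(r)>0\}$. Then $\Theta=0$ on $[0,r_0]$. On $(r_0,\infty)$ the function $\Theta$ is $C^1$, and with (\ref{ELb}) we have
\begin{equation}\label{system}
\Theta'=\frac{\Theta_+^2}{rF^2}+rF^2Y,\qquad Y'=\frac{\Theta_+}r-2\mu FF' .
\end{equation}

Suppose $\Theta<0$ on a maximal interval. There $F'=0$, so $F$ and $Y$ are constant. Since $\Theta$ starts from zero, $Y<0$. Then $\Theta$ keeps decreasing and the interval is unbounded, which contradicts $Y(\infty)=0$. Hence $\Theta\ge0$.

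Suppose next that $\Theta(r_1)=0$ for some $r_1>r_0$. This is a minimum of $\Theta$, so $Y(r_1)=0$. Because $\mu>0$ we have $Y'\le\Theta/r$. Integrating (\ref{system}) from $r_1$ in either direction gives
\[
0\le\Theta(r)\le C\Big|\int_{r_1}^r\Theta\Big|
\]
on compact subsets of $(r_0,\infty)$. Gronwall's inequality yields $\Theta\equiv0$, and then $Y\equiv0$ and $F'\equiv0$. By continuity $F\equiv1$, so $\RR\ge\pi n$, which is a contradiction.

Therefore $S=F'-Fb/r$ a.e., and $S>0$ on $(r_0,\infty)$. The inequality $F'\ge Fb/r$ forces $F(0)=0$. By (\ref{R2}), $\RR(F,b)$ is the true energy of the configuration (\ref{ansatz}). By (\ref{compare}) this configuration minimizes $\E$, so it is a static solution. Finally, $b$ is monotone because $-b'/r=h(F)\ge0$, and finite energy gives $b(\infty)=0$. So it is the $n$-vortex, and $\min\RR=\E_n$. Uniqueness for the radial initial value problem gives $r_0=0$.

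Suppose that $\E(\phi,A)=\E_n$. Then the pair in (\ref{compare}) is the $n$-vortex, so $m<1$ a.e.\ and $G(F)$ has nonzero derivative a.e. The Brothers-Ziemer theorem \cite{BZ} states that if equality holds in the P\'olya-Szeg\H{o} inequality, and the rearranged function has nonzero gradient a.e., then the function is a translate of its rearrangement. After a translation we thus have $\rho=F(|x|)$. The two squares in (\ref{squares}) vanish, so $J$ and $B$ are also those of the $n$-vortex $(\phi_n,A_n)$. Hence $A-A_n=\nabla\chi$ for some $\chi$, and $e^{-i\chi}\phi/\phi_n$ is constant.

For the last assertion, let $c=n'/n>1$. The pair $\big(F(r/\sqrt c),\,c\,b(r/\sqrt c)\big)$ is admissible for $n'$. At corresponding points $W$ and $P$ are unchanged, and the new $S$ is at most $c^{-1/2}$ times the old one. Therefore
\[
\E_{n'}\le c\,\E_n-\pi(c-1)\int_0^\infty S^2r\,dr<c\,\E_n .
\]
This completes the proof of Theorem \ref{ground}.

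\section{Two dimensional vortices}
\label{twod}

We now turn to the dynamics, with no symmetry assumed. Let $\langle\cdot,\cdot\rangle_\gamma$ be the real $L^2$ product with weight $\gamma$ on the scalar component, and let $L_u$ be the linearization at $u$ of the map $u\mapsto(\sigma_+,P_+)$. A tangent vector to $\M_n$ at $y$ is a $\xi\in H^1$ with $L_y\xi=0$.

\begin{theorem}\label{main}
Fix any initial configuration of winding number $n\ge0$, and any $\gamma_0>0$. There are $\epsilon_0,C>0$ such that the following hold when $|\epsilon|+|\gamma-\gamma_0|\le\epsilon_0$, with
\[
T=8(n+2)\max(1,\gamma).
\]
(a) For all $0\le t\le t'$,
\begin{equation}\label{twoscale}
Q(t)\le Ce^{-t/T}+C\epsilon^2,\qquad \int_t^{t'}\|\dot u\|\le Ce^{-t/2T}+C|\epsilon|(1+t'-t).
\end{equation}
If $Q(0)\le2\pi-\beta$ with $\beta>0$, then $\epsilon_0$ and $C$ depend only on $n$, $\beta$, $\gamma_0$ and $\sup\rho(0)$.

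(b) For $\epsilon=0$ and $\gamma=\gamma_0$ there is $u_\infty\in\M_n$ with
\[
\|\phi(t)-\phi_\infty\|+\|A(t)-A_\infty\|_{H^1}\le Ce^{-t/2T}.
\]

(c) Every sequence $\epsilon\to0^\pm$, $\gamma\to\gamma_0$ has a subsequence along which $u(s/|\epsilon|)$ converges in $L^2_{\rm loc}$, locally uniformly in $s>0$, to a curve $y(s)\in\M_n$. This curve is Lipschitz in $L^2$, starts at $u_\infty$, and for a.e.\ $s$ satisfies
\begin{equation}\label{slow}
\langle y'(s),\xi\rangle_{\gamma_0}=\mp\,dU(\xi)\qquad\text{for all $\xi$ tangent to $\M_n$ at $y(s)$}.
\end{equation}
\end{theorem}

The obstacle for large data is that vortices and anti-vortices might drift apart forever, carrying excess to infinity. To exclude this we first study configurations with small $g$.

\subsection{Nearly static configurations}

In this subsection all configurations are regular, with $\E_c\le M$ and $\rho\le M$. We use Taubes' classification \cite{Taubes,JT}. A smooth finite-energy static solution at $\lambda=1$ is either a vacuum ($e\equiv0$) or has $w>0$ everywhere. In the second case it is a vortex solution ($e_+\equiv0$, winding number at least $1$) or an anti-vortex solution ($e_-\equiv0$, winding number at most $-1$). An anti-vortex solution has $\int e_+\ge2\pi$.

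We will need a version of $B$ that can be controlled pointwise. Put $H=B+(1-\Delta)^{-1}\curl\alpha$. Then
\begin{equation}\label{H}
\|H-B\|_{H^1}\le g,\qquad (1-\Delta)H=2\omega .
\end{equation}

\begin{lemma}\label{compact}
Take a sequence of configurations with $g\to0$, translated arbitrarily. Along a subsequence there is a finite-energy static solution at $\lambda=1$ such that $w$ and $H$ converge locally uniformly to its $w$ and $B$, while $B$, $|D\phi|$ and $|\sigma_\pm|$ converge in $L^4_{\rm loc}$.
\end{lemma}

\begin{proof}
Since $\nabla^\perp B=\alpha-J$, the field $B$ is bounded in $H^1$. On any disc, $A$ is then bounded in $H^2$ in a Coulomb gauge. The equation $D^2\phi=\tau-w\phi/2$ bounds $\phi$ in $H^2$ on smaller discs. So $\omega$ is bounded in $L^2_{\rm loc}$, and $H$ is bounded in $H^2_{\rm loc}$ by (\ref{H}). Rellich's theorem and a diagonal argument give limits on all discs. They solve the static equations, are smooth by elliptic regularity, and agree up to gauge on overlaps. The resulting solution has energy at most $M$ by Fatou's lemma.
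\end{proof}

\begin{lemma}\label{cores}
Given $a>0$ there is $\delta=\delta(a,M)\in(0,\frac12)$ with the following property. For any $R\ge2$ and $\beta>0$, if $g$ is small enough, then the compact set $Z=\{|w|\ge\delta\}$ is the union of $Z_\pm=Z\cap\{\pm H>0\}$, and:

(i) if $x\notin Z$, then the $L^4$ norm of $D\phi$ and the $L^2$ norms of $P_+$ and $P_-$ on $\DD_2(x)$ are at most $a$;

(ii) if $x\in Z_\pm$, then $\|P_\pm\|_{L^2(\DD_2(x))}\le a$, and both $w$ and $\pm H$ are positive on $\DD_{2R}(x)$;

(iii) if $Q\le2\pi-\beta$, then $Z_-$ is empty.
\end{lemma}

\begin{proof}
In each case we argue by contradiction and apply Lemma \ref{compact} centred at the offending points. If (i) failed along a sequence with $\delta,g\to0$, the limit would have $w(0)=0$. It would then be a vacuum, for which the norms vanish. This fixes $\delta$. A limit centred at points of $Z$ is not a vacuum, so it has $P_\pm\equiv0$ and $\pm B=w/2>0$ for one choice of sign. This gives the splitting and (ii). A limit centred at points of $Z_-$ is an anti-vortex solution, so $\liminf Q\ge2\pi$ by Fatou's lemma. This gives (iii).
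\end{proof}

From now on $a$ is a small absolute constant and the conclusions of Lemma \ref{cores} are in force. Summing the Sobolev inequality over unit squares gives an absolute constant $C_0$ such that
\begin{equation}\label{sob}
\int|V|f^2\le C_0\|f\|_{H^1}^2\sup_{f(x)\ne0}\|V\|_{L^2(\DD_2(x))} .
\end{equation}
The next lemma localizes the coercivity of $(\sigma_+,P_+)$ that underlies the small-excess theory in \cite{Zhao}.

\begin{lemma}\label{coercive}
Let $K=\max(4,8\E_c/\pi)$. If $\eta:\mathbb R^2\to[0,1]$ is Lipschitz and vanishes on $Z_\mp$, then
\begin{equation}\label{local}
\int\eta^2e_\pm\le Kg^2+2K\int|\nabla\eta|^2e_\pm .
\end{equation}
If $Z_\mp$ is empty, then $\int e_\pm\le Kg^2/2$.
\end{lemma}

\begin{proof}
By symmetry we take the upper sign. Put $\psi=\eta\sigma_+$ and $q=\eta P_+$. We have $\|D_-\psi\|^2=\|D\psi\|^2+\int B|\psi|^2$ and $\partial_-(\bar\phi\psi)=\bar\sigma_+\psi+\bar\phi D_-\psi$. Integrating the cross terms by parts, we find
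\begin{align*}
\mathcal D&:=\|D_-\psi+q\phi\|^2+\|\bar\phi\psi+\partial_+q\|^2\\
&=\int\Big(|D\psi|^2+\frac{1+\rho^2}2|\psi|^2+|\nabla q|^2+\rho^2q^2-3P_+|\psi|^2\Big).
\end{align*}
Take $12C_0a\le1$. By (i), (ii), (\ref{sob}) and $|\nabla|\psi||\le|D\psi|$, the cubic term is at most $\frac14(\|D\psi\|^2+\|\psi\|^2)$ in size.

Next, the Sobolev inequality $\|f\|\le(4\pi)^{-1/2}\|\nabla f\|_{L^1}$ with $f=q^2$ gives $\int wq^2\le\pi^{-1/2}\|w\|\,\|q\|\,\|\nabla q\|$. Since $\rho^2+w=1$ and $\|w\|^2\le8\E_c$,
\[
\|q\|^2\le2\int\rho^2q^2+\frac{8\E_c}\pi\|\nabla q\|^2 .
\]
Thus $2\int\eta^2e_+\le K\mathcal D$. By (\ref{dirac}), $\mathcal D\le2g^2+4\int|\nabla\eta|^2e_+$, and $\mathcal D=g^2$ when $\eta\equiv1$.
\end{proof}

We now come to the main estimate. It is a gradient inequality of \L ojasiewicz-Simon type \cite{Simon}, and is analogous to Topping's quantization estimate for almost harmonic maps \cite{Topping}. The quadratic bound is one-sided, because the attraction between vortices and anti-vortices lowers the energy.

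\begin{proposition}\label{loj}
For every $M$ and $\beta>0$ there are $g_0,C>0$ such that, whenever $g\le g_0$, some integer $k$ satisfies
\[
-\beta\le\E_c-\pi k\le Cg^2 .
\]
\end{proposition}

\begin{proof}
Within this proof $C$ denotes absolute constants. Let $N_\pm(\ell)$ be the $\ell$-neighbourhood of $Z_\pm$. By (ii), $N_+(2R)$ and $N_-(2R)$ are disjoint. Choose $1$-Lipschitz cutoffs $0\le\eta_\pm\le1$ equal to $1$ on $N_\pm(1)$ and to $0$ outside $N_\pm(2)$. Define
\[
p_\pm=\tfrac12w\mp H,\qquad h=H+\eta_+p_+-\eta_-p_-,\qquad v=\tfrac12w-|h| .
\]
On $N_\pm(2R)$ we have $\pm h>0$ and hence $v=(1-\eta_\pm)p_\pm$. In particular $h=\pm w/2$ and $v=0$ on $N_\pm(1)$, and there we read $\omega_h$ as $\pm\omega$. Outside $N_+(2)\cup N_-(2)$ we have $v=\min(p_+,p_-)$. Outside $Z$ we have $\frac12\le\rho^2\le\frac32$.

\emph{Step 1: an identity.} Enclose $Z_\pm$ in a smooth open set $O_\pm$ whose closure lies in $N_\pm(1)$. The integral of $\omega_h$ over $O_\pm$ is $\pm\frac12\oint_{\partial O_\pm}(A+J)$. By (\ref{omegah}), the exterior contributes $\pm\frac12\oint_{\partial O_\pm}wJ/\rho^2$ for each sign. Since $A+J/\rho^2$ is the gradient of the phase of $\phi$, we get $\int\omega_h=\pi k$ with $k$ an integer.

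From $\Delta w=-2|D\phi|^2+w\rho^2-2{\rm Re}(\bar\phi\tau)$ we obtain
\[
\dv\frac{v\nabla w}{\rho^2}=\frac{\nabla v\cdot\nabla w}{\rho^2}+vw+2v\Big(\frac{X_+\cdot X_-}{\rho^4}-{\rm Re}\frac\tau\phi\Big).
\]
This has integral zero. Subtract it and $2\omega_h$ from $2e$, and complete the squares. Because $w/2-v=|h|$, the terms $|\nabla(w/2-v)|^2$ and $(w/2-v)^2$ cancel against $|\nabla h|^2$ and $h^2$. What remains is
\begin{equation}\label{identity}
2(\E_c-\pi k)=I-\int\Big(\frac{|\nabla v|^2}{\rho^2}+v^2\Big)-2\int v\Big(\frac{X_+\cdot X_-}{\rho^4}-{\rm Re}\frac\tau\phi\Big),
\end{equation}
where $I=\int\big(|J^\perp-\nabla h|^2/\rho^2+(B-h)^2\big)$. On $N_\pm(1)$ the integrand of $I$ is $2e_\pm$.

\emph{Step 2: the error terms.} Put
\[
\Lambda=\sum_\pm\int_{N_\pm(2)}e_\pm,\qquad d=|\alpha|+|H-B|+|\nabla(H-B)| .
\]
By (\ref{X}) and (\ref{H}),
\begin{equation}\label{errors}
\|d\|\le3g,\qquad |J^\perp-\nabla H|\le d,\qquad |p_\pm-P_\pm|+|\nabla p_\pm-X_\pm|\le d .
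\end{equation}
It follows that $I\le C(g^2+\Lambda)$.

Let $\sigma=\min(|\sigma_+|,|\sigma_-|)$, so that $|X_+\cdot X_-|\le C|D\phi|\,\sigma$ outside $Z$. On $N_\pm(2)$ we have $\sigma^2\le2e_\pm$. Elsewhere $\nabla v$ equals $\nabla p_+$ or $\nabla p_-$ a.e., so $\sigma\le C(|\nabla v|+d)$. Also $\|vD\phi\|\le Ca\|v\|_{H^1}$ by (i) and (\ref{sob}). The last integral in (\ref{identity}) is therefore bounded in size by
\[
Ca\|v\|_{H^1}\big(\|v\|_{H^1}+g+\sqrt\Lambda\big)+Cg\|v\| .
\]
For $a$ small enough we obtain
\begin{equation}\label{both}
-C\big(g^2+\Lambda+\|v\|_{H^1}^2\big)\le2(\E_c-\pi k)\le C(g^2+\Lambda)-\tfrac13\|v\|_{H^1}^2 .
\end{equation}

\emph{Step 3: the upper bound.} Use (\ref{local}) with $\eta=1$ on $N_\pm(R)$, $\eta=0$ outside $N_\pm(2R)$ and $|\nabla\eta|\le1/R$. In the intermediate region $v=p_\pm$, so (\ref{errors}) gives $e_\pm\le C(v^2+|\nabla v|^2+d^2)$ there. Hence
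\[
\Lambda\le CK\big(g^2+R^{-2}\|v\|_{H^1}^2\big).
\]
When $R$ is large in terms of $M$, the negative term in (\ref{both}) absorbs the last term. This gives $\E_c-\pi k\le CKg^2$.

\emph{Step 4: the lower bound.} Use (\ref{local}) with $\eta=\min(1,{\rm dist}(x,Z_\mp)/R)$. Since $e_\pm\le2e$, the integral of $e_\pm$ outside $N_\mp(R)$ is at most $CK(g^2+M/R^2)$. By (\ref{errors}), $v^2+|\nabla v|^2$ is at most $C(e_\pm+d^2)$ on $N_\pm(R)$, and at most $C(e_++e_-+d^2)$ elsewhere. So
\[
\Lambda+\|v\|_{H^1}^2\le CK(g^2+M/R^2).
\]
Choosing first $R$ large and then $g_0$ small, we get the lower bound from (\ref{both}).
\end{proof}

\subsection{Vortex Formation}

For $|\epsilon|\le\frac12$ the monotonicity of $\E$ gives $\E_c(t)\le3\E_c(0)$. The results above therefore apply along the flow with a fixed $M$. Write $\Gamma=\max(1,\gamma)$.

\subsubsection{Critical coupling}

We first show that $Q(t)\to0$ for every solution with $\epsilon=0$. Since
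\[
\dot\E_c=-\|\tau\|^2/\gamma-\|\alpha\|^2\le-g^2/\Gamma,
\]
the energy decreases to a limit $\E_\infty$, and $g(t_j)\to0$ along some sequence $t_j\to\infty$. Proposition \ref{loj}, with $\beta$ arbitrarily small, shows that $\E_\infty\in\pi\mathbb Z$.

Now apply the proposition with $\beta=1$, reducing $g_0$ so that $Cg_0^2\le1$. At late times $\E_c-\E_\infty\le1$. If $g\le g_0$ at such a time, then $|\pi k-\E_\infty|\le2$, so $\pi k=\E_\infty$. Hence $\E_c-\E_\infty\le g^2/g_0^2$ at all late times, this being trivial when $g>g_0$. It follows that $\E_c-\E_\infty$ decays exponentially. So does $\int_t^{t+1}\|\dot u\|$, which is at most $C(\E_c(t)-\E_\infty)^{1/2}$. In particular $w(t)$ converges in $L^2(\mathbb R^2)$.

The sets $Z(t_j)$ then stay in a fixed disc. Otherwise Lemma \ref{compact} would give unit discs escaping to infinity on which the $L^2$ norm of $w(t_j)$ does not tend to zero. Take $R$ larger than the diameter of the fixed disc, recalling that $\delta$ does not depend on $R$. By (ii), one of $Z_\pm(t_j)$ is empty for large $j$. Since $\int e_--\int e_+=2\pi n\ge0$, Lemma \ref{coercive} gives $Q(t_j)\le Kg(t_j)^2/2$ in either case. Thus $Q(t)\to0$.

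\subsubsection{Nearby couplings}

For general $\epsilon$ we have $\gamma\dot\phi=\tau+\epsilon w\phi/2$ and $\dot A=\alpha$, so
\begin{equation}\label{Qdot}
\dot Q=-\frac{\|\tau\|^2}\gamma-\|\alpha\|^2-\frac\epsilon{2\gamma}{\rm Re}\int\bar\tau w\phi\le-\frac{g^2}{2\Gamma}+C_1\epsilon^2 .
\end{equation}
Suppose first that $Q(0)\le2\pi-\beta$, where we may take $\beta\le\pi$. As long as $Q\le2\pi-\beta/2$ we have $K\le8(n+2)$. By Lemma \ref{cores}(iii) and Lemma \ref{coercive}, either $g$ exceeds a fixed positive number or $Q\le4(n+2)g^2$. Therefore
\[
\dot Q\le-\min(c_0,Q/T)+C_1\epsilon^2
\]
for some $c_0>0$, which we choose with $c_0T\le\pi$. Let $C_1\epsilon^2\le c_0/2$. Then $Q$ decreases at rate at least $c_0/2$ until $Q\le c_0T$, and it stays below that level afterwards. Gronwall's inequality gives the first bound in (\ref{twoscale}), with the stated uniformity.

For arbitrary data, the flow with $\epsilon=0$ and $\gamma=\gamma_0$ has $Q(t_0)<\pi$ at some time $t_0$. By continuous dependence the same is true for nearby $(\epsilon,\gamma)$. We apply the previous paragraph from time $t_0$, and use $Q\le M$ before it.

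Integrating (\ref{Qdot}) gives $\int_t^{t+1}g^2\le C(Q(t)+\epsilon^2)$. Since $\|\dot u\|\le C(g+|\epsilon|)$, the Cauchy-Schwarz inequality and a sum over unit intervals give the second bound in (\ref{twoscale}). This proves (a).

For $\epsilon=0$, part (a) shows that $u(t)-u(0)$ converges in $L^2$ at the stated rate and that $\sigma_+,P_+\to0$. So the limit $u_\infty$ lies in $\M_n$. The $H^1$ bound on $A-A_\infty$ follows from
\begin{equation}\label{gauss}
\curl A=\tfrac12w-P_+,\qquad \partial_t\dv A=\dv J=\gamma\,{\rm Im}(\bar\phi\dot\phi).
\end{equation}
This proves (b).

\subsection{Vortex Interactions}

Put $y_\epsilon(s)=u(s/|\epsilon|)$. On bounded intervals of $s$, (\ref{twoscale}) and (\ref{gauss}) bound $A-A(0)$ in $H^1$, and the energy then bounds $\phi$ in $H^1_{\rm loc}$. For $s'\ge s\ge s_0>0$ we also have
\[
\|y_\epsilon(s')-y_\epsilon(s)\|\le C(s'-s)+o(1).
\]
The Arzel\`a-Ascoli theorem gives a subsequence converging to a Lipschitz curve $y$. The first bound in (\ref{twoscale}) shows that $y(s)\in\M_n$.

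For fixed $t$ and small $\epsilon$ we have $\|y_\epsilon(s)-u(t)\|\le C(e^{-t/2T}+|\epsilon|+s)$. Let $\epsilon\to0$, using continuous dependence, and then let $t\to\infty$. This gives $\|y(s)-u_\infty\|\le Cs$.

For a test field $\xi\in C_c^\infty$, equation (\ref{floweq}) reads
\[
\langle y_\epsilon',\xi\rangle_\gamma=\mp\,dU(\xi)-\langle\Sigma_\epsilon,L_{y_\epsilon}\xi\rangle,\qquad \Sigma_\epsilon=(\sigma_+,P_+)/|\epsilon| .
\]
By (\ref{twoscale}), $\Sigma_\epsilon$ is bounded in $L^2$ uniformly for $s\ge s_0$, so it has a weak limit $\Sigma$ along a further subsequence. The coefficients of $L_{y_\epsilon}$ and $dU$ converge strongly in $L^2_{\rm loc}$. The equation therefore passes to the limit. It holds for a.e.\ $s$ and, by density, for all $\xi\in H^1$. When $\xi$ is tangent to $\M_n$ the term containing $\Sigma$ vanishes, and we obtain (\ref{slow}). This completes the proof of Theorem \ref{main}.

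The restriction of $U$ to $\M_n$ is the usual interaction potential of nearly critical vortices \cite{Stuart}. Unless $u_\infty$ is one of its critical points, (\ref{slow}) shows that no limit curve is constant. The formed vortices then move a distance of order one in $L^2$ in a time of order $|\epsilon|^{-1}$, and by (\ref{twoscale}) they cannot do so sooner. In this sense
\begin{equation}
T_{\rm short}\le8(n+2)\max(1,\gamma),\qquad T_{\rm long}\asymp|\kappa^2-\kappa_c^2|^{-1}.
\end{equation}

\section{Conclusions}
\label{concl}

We have proved that the two timescales observed in \cite{MCK} are present near critical coupling for data of any finite energy, and we have found the rate at which the longer one diverges. At critical coupling, vortices and anti-vortices cannot escape from each other, and the flow always converges exponentially. Throughout the type I range the giant vortex is the unique ground state, and it is strictly bound against every decay into smaller vortices.

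These results have limits. The time $T$ is an upper bound and is not meant to match the fitted values in \cite{MCK}. We do not address the stretched exponential used there at the earliest times. When $Q(0)\ge2\pi$ our constants depend on the initial configuration, as one should expect, since a distant vortex anti-vortex pair annihilates very slowly.

Two questions remain. We have not shown that every type I trajectory ends at the $n$-vortex, which would require ruling out other static solutions. For $\kappa>\kappa_c$ the natural counterpart of Theorem \ref{ground} is the bound $\E\ge n\E_1$, and our argument does not give it because it needs $\mu>0$.

\appendix
\section{Some Details on Existence}

The argument is standard; see \cite{Zhao} for $\lambda=\gamma=1$. Write $u=u^*+(\psi,\zeta)$. For a continuous finite-energy configuration with $\rho\to1$, making the phase equal to $n\theta$ outside a disc gives $\psi\in H^1$ and $\zeta,\curl\zeta\in L^2$. A further gauge transformation by $(1-\Delta)^{-1}\dv\zeta$ puts $\zeta$ in $H^1$.

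To solve (\ref{floweq}), set $V=\dv\zeta$ and add $i\gamma V\phi$ and $\nabla V$ to the two right hand sides. The gauge transformation by $-\int_0^tV$ removes these terms again. The modified system is a semilinear heat equation for $(\psi,\zeta)$. Its worst nonlinear terms are cubic in the fields, or products of a field and a first derivative, so the nonlinearity is locally Lipschitz from $H^1$ to $H^{-1/2}$. The contraction argument \cite{Henry} gives a unique solution, which exists as long as its $H^1$ norm stays bounded. For $t>0$ it lies in every $H^k$ and depends continuously on $(\lambda,\gamma)$.

The maximum principle for $\gamma\partial_t\rho^2\le\Delta\rho^2+\lambda\rho^2(1-\rho^2)$ bounds $\rho$. The energy identity bounds $D\phi$, $B$ and $w$ in $L^\infty_tL^2_x$, and it bounds the right hand sides of (\ref{floweq}) in $L^2_tL^2_x$. From $\partial_tV-\Delta V=\dv\alpha$ we get
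\[
\|V(t)\|^2+\int_0^t\|\nabla V\|^2\le\|V(0)\|^2+\E(0).
\]
Hence $(\dot\psi,\dot\zeta)$ is bounded in $L^2_tL^2_x$ on finite intervals, and $(\psi,\zeta)$ is bounded in $L^2$. The bounds on $V$, $B$ and $D\phi$ then control the $H^1$ norm, so the solution is global. The same estimate shows that $\int_0^tV$ depends continuously on $(\lambda,\gamma)$ in $H^1$. The solution of (\ref{floweq}) therefore depends continuously on $(\lambda,\gamma)$ in $L^2$.

\end{document}
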